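\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lv}{\preccurlyeq}
\newcommand{\gv}{\succcurlyeq}
\newcommand{\LL}{\mathsf L}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\title{Sub-convexity for symmetric square $L$-functions in the spectral and weight aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
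Let $f$ be a Hecke cusp form for $SL_2(\Z)$, either a Maass form of spectral parameter $T$ or a holomorphic form of weight $T$. We prove that
$$L(\tfrac12+it,\sym^2f)\ll(1+|t|)^C\,T^{1/2-\delta}$$
for absolute constants $C,\delta>0$. We also break convexity for every level one cusp form on $PGL(3)$ with a bounded archimedean parameter, and for its Rankin--Selberg convolution with a fixed cusp form on $PGL(3)$. The proof uses amplification, effective equidistribution of unipotent orbits, and a pigeonhole argument in an infinite dimensional group of symplectic maps.
\end{abstract}
\maketitle

\section{Introduction}

An automorphic $L$-function of analytic conductor $Q$ is $O(Q^{1/4+\varepsilon})$ on the critical line. The sub-convexity problem asks for a smaller exponent. A central case is the symmetric square $L$-function of a varying cusp form $f$ on the modular surface, because it controls the distribution of the mass of $f$ (see \cite{IS}). If $f$ has spectral parameter or weight $T$, then $L(1/2,\sym^2f)$ has conductor $T^2$ rather than $T^3$, and the convexity bound is $T^{1/2+\varepsilon}$. Our purpose is to save a power of $T$.

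For $GL(1)$ and $GL(2)$ the problem has been solved, through the work of Weyl, Burgess, Duke--Friedlander--Iwaniec \cite{DFI} and Michel--Venkatesh \cite{MV}, among others. Raju \cite{Ra} treated $L(s,f\times g)$ for two varying forms of distinct prime levels, and Hu, Michel and Nelson \cite{HMN} allow some joint ramification. Both leave out $f\times f$, where the conductor drops. On $GL(3)$, Li \cite{LiX} and Munshi \cite{Mu} obtained sub-convexity in the $t$-aspect. The spectral aspect bounds of Blomer and Buttcane \cite{BB}, and of Nelson \cite{Ne} on $GL(n)$, require all archimedean parameters to be large. This excludes the symmetric squares.

For the symmetric square itself, Soundararajan \cite{So1} saved $(\log T)^{1-\varepsilon}$ in the weight aspect. Khan and Young \cite{KY} saved a power for Maass forms when $\operatorname{Im}s$ is at least a certain power of $T$. Mitra \cite{Mi} recently treated a family of level $p^2$ in which the conductor does not drop. To our knowledge, no power saving in $T$ was known at a fixed point of the critical line.

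\begin{theorem}\label{main}
There are absolute constants $C,\delta>0$ with the following property. Let $f$ be a Hecke--Maass cusp form for $SL_2(\Z)$ of Laplace eigenvalue $\frac14+T^2$, or a holomorphic Hecke cusp form for $SL_2(\Z)$ of weight $T$. Then for $\operatorname{Re}s=1/2$,
$$L(s,\sym^2f)\ll|s|^C\,T^{1/2-\delta}.$$
\end{theorem}

Self-duality plays no part in the proof. Let $\Pi$ be a cuspidal automorphic representation of $PGL(3)$ over $\mathbb Q$ of level one, and let $(\mu_1,\mu_2,\mu_3)$ be the infinitesimal character of $\Pi_\infty$. Put
$$T(\Pi)=2+\max|\mu_j|,\qquad T_0(\Pi)=2+\min|\mu_j|.$$

\begin{theorem}\label{general}
There are absolute constants $C,\delta>0$ such that for any two such representations $\Pi,\Pi'$ and $\operatorname{Re}s=1/2$,
\begin{align*}
L(s,\Pi)&\ll\big(|s|\,T_0(\Pi)\big)^C\,T(\Pi)^{1/2-\delta},\\
L(s,\Pi\times\Pi')&\ll\big(|s|\,T_0(\Pi)\,T(\Pi')\big)^C\,T(\Pi)^{3/2-\delta}.
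\end{align*}
\end{theorem}

\begin{remark}
We do not compute $\delta$. Apart from standard facts, the proof depends on the effective equidistribution theorem in the preprint \cite{LMWY} of Lindenstrauss, Mohammadi, Wang and Yang, which we quote as Theorem \ref{ratner}.
\end{remark}

The main new step is Theorem \ref{corr}. It says that a high frequency function on $SL_3(\Z)\backslash SL_3(\R)$, if it has nilpotent frequency and well spread mass, cannot correlate with its image under a certain non-linear canonical transformation. This takes the place of a shifted convolution estimate.

Quantum unique ergodicity on the modular surface is due to Lindenstrauss \cite{Lin}, Soundararajan \cite{So2} and Holowinsky--Soundararajan \cite{HS}. The known rates are logarithmic \cite{HS,Hu,Zen}. Theorem \ref{main} gives a polynomial rate for incomplete Eisenstein series.

\begin{corollary}
Let $f$ be as in Theorem \ref{main}, and let $m_f$ be the probability measure on $SL_2(\Z)\backslash\mathbb H$ proportional to $|f|^2y^{-2}dx\,dy$, or to $y^{T}|f|^2y^{-2}dx\,dy$ if $f$ is holomorphic. For $\psi\in C_c^\infty(0,\infty)$,
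$$\int\sum_{\gamma\in\Gamma_\infty\backslash SL_2(\Z)}\psi(\operatorname{Im}\gamma z)\,dm_f(z)=\frac3\pi\int_0^\infty\psi(y)\frac{dy}{y^2}+O_\psi(T^{-\delta/2}).$$
\end{corollary}
\begin{proof}
Write the sum as a Mellin integral of $E(z,s)$ and move to $\operatorname{Re}s=1/2$. The pole gives the main term. On that line, unfolding and Stirling's formula give
$$\int E(z,s)\,dm_f\ll|s|^{O(1)}T^{-1/2}\frac{|L(s,\sym^2f)|}{L(1,\sym^2f)}.$$
The denominator is $\gg T^{-\varepsilon}$ by \cite{HL}.
\end{proof}

We do not obtain a polynomial rate for cuspidal test functions. That requires sub-convexity for $L(1/2,\sym^2f\times g)$ with $g$ on $GL(2)$, which our method does not give.

Several ingredients are borrowed. We use amplification \cite{DFI} in the period form of \cite{MV}. The use of microlocalized vectors, and of Ratner theory for the high frequency vectors of a fixed representation, is due to Nelson and Venkatesh \cite{NV}. Such vectors were constructed in the Kirillov model by Nelson \cite{Ne}. Section \ref{s6} is in the spirit of the spectral gap arguments of Dolgopyat \cite{Do} and Bourgain--Gamburd \cite{BG}, though it does not use their results.

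Section \ref{s2} collects the automorphic background. In Section \ref{s3} we reduce the problem to one correlation integral, and Section \ref{s4} explains how it will be bounded. Sections \ref{s5} and \ref{s6} carry this out, and Section \ref{s7} completes the proofs.

\section{Review of automorphic forms}\label{s2}

Let $G=PGL_3(\R)$, which we identify with $SL_3(\R)$. Let $\Gamma=SL_3(\Z)$ and $X=\Gamma\backslash G$. For $g\in SL_3(\R)$, let $\|g\|$ be the largest absolute value of an entry of $g$ or $g^{-1}$, and put
$$\rho(g)=\min\{|g^{-1}v|:\ v\ne0\text{ an integral column vector}\}.$$
Distances in $G$ refer to a left-invariant Riemannian metric. The matrix units $E_{jk}$ act on functions by differentiation on the right.

Let $P\subset PGL_3(\R)$ be the group of matrices with last row $(0,0,1)$, with left Haar measure $dp$. Put $\Gamma_P=\Gamma\cap P$, and embed $GL_2$ in $P$ as the upper left block. Let $N_n\subset GL_n$ be the upper unipotent group.

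\subsection{Fourier expansions}
Whittaker functions transform by the character $e^{i(n_{12}+n_{23})}$ of $N_3(\R)$. In a generic irreducible unitary representation of $G$, a smooth Whittaker function is determined by its restriction to $GL_2(\R)$. Every smooth equivariant function that is compactly supported modulo $N_2(\R)$ is such a restriction \cite{Ja}. The inner product
$$\langle W,W'\rangle=\int_{N_2(\R)\backslash GL_2(\R)}W\overline{W'}\,dh$$
is $G$-invariant \cite{Ba}.

For a pair $m=(m_1,m_2)$ of positive integers put $|m|=m_1m_2^2$. To a family of Whittaker functions $W_m$ we attach the function
$$[W_m](p)=\sum_m\frac1{m_1m_2}\sum_{\gamma\in N_2(\Z)\backslash GL_2(\Z)}W_m\big(\diag(4\pi^2m_1m_2,2\pi m_2,1)\gamma p\big)$$
on $\Gamma_P\backslash P$. Write $D=|\det h|$. With suitably normalized measures, Parseval's identity and unfolding give
\begin{equation}\label{parseval}
\int_{\Gamma_P\backslash P}[W_m]\overline{[W'_m]}\,dp=\sum_m\langle W_m,D^{-1}W'_m\rangle.
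\end{equation}

Let $\Pi$ be cuspidal of level one, with Hecke eigenvalues $\lambda(m)$. Each Whittaker function $W$ of $\Pi_\infty$ gives a cusp form $\phi_W$ on $X$ whose restriction to $P$ is $[\lambda(m)W]$. We have the Hecke relation \cite[Ch.~6]{Go}
\begin{equation}\label{hecke}
\lambda(n,1)\lambda(m)=\sum_{\substack{n_1n_2n_3=n\\ n_2\mid m_1,\ n_3\mid m_2}}\lambda\Big(\frac{m_1n_1}{n_2},\frac{m_2n_2}{n_3}\Big).
\end{equation}
Rankin--Selberg theory and the bounds of \cite{Li} give
\begin{equation}\label{RS}
\sum_{|m|\le x}|\lambda(m)|^2\ll_\varepsilon T(\Pi)^\varepsilon x\quad(x>0),\qquad\|\phi_W\|^2=c_\Pi\|W\|^2,\quad c_\Pi\ll_\varepsilon T(\Pi)^\varepsilon.
\end{equation}
The constant $c_\Pi$ is the same for $\Pi$ and its contragredient.

\begin{lemma}\label{cusp}
For all $W$ and $y>0$, the integral of $|\phi_W|^2$ over $\{g\in X:\rho(g)\le y\}$ is $O_\varepsilon(T(\Pi)^\varepsilon y^3\|W\|^2)$.
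\end{lemma}
\begin{proof}
After applying $g\mapsto{}^tg^{-1}$, it suffices to bound the integral of $|\phi_W|^2$ against the number of primitive row vectors $v$ with $|vg|\le y$. Unfold, and write $g=pk$ with $k\in SO(3)$. The condition becomes $|\det p|\ge y^{-3}$. By \eqref{parseval}, the integral over $p$ is at most
$$\int|W(hk)|^2D^{-1}\sum_{|m|\le Dy^3}|\lambda(m)|^2\,dh.$$
Now use \eqref{RS} and the invariance of the inner product.
\end{proof}

We also need minimal Eisenstein series. Let $\nu\in\R^3$ with $\sum\nu_j=0$, and let $\lambda_\nu(m)$ be the Hecke eigenvalues with Satake parameters $\ell^{i\nu_j}$ at each prime $\ell$. Then $\lambda_\nu(m)$ is a sum of $\lambda_0(m)\ll|m|^\varepsilon$ terms $\prod n_j^{i\nu_j}$ with $n_1n_2n_3=|m|$. For $\nu_1>\nu_2>\nu_3$, let $E_\nu(W)$ be the Eisenstein series whose non-degenerate Fourier terms on $P$ are $[\lambda_\nu(m)W]$.

This normalization differs from the usual one by the factor $\prod_{j<k}\zeta(1+i\nu_j-i\nu_k)$. The Jacquet integral is continuous in $\nu$ and unitary up to a constant \cite[Appendix A]{FLO}. So for a compact subset $\mathcal N$ of the chamber with $|\nu|\le1$, Langlands' inner product formula gives
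\begin{equation}\label{langlands}
\Big\|\int_{\mathcal N}E_\nu(W_\nu)\,d\nu\Big\|_{L^2(X)}^2\ll\int_{\mathcal N}\|W_\nu\|^2\prod_{j<k}|\nu_j-\nu_k|^{-2}\,d\nu.
\end{equation}

\subsection{Approximate functional equation}\label{afe}
We argue by contradiction. Suppose that one of the bounds of Theorem \ref{general} fails for every $C$ and $\delta$. In view of the convexity bound, there is then a sequence of counterexamples with $T=T(\Pi)\to\infty$ and
$$|s|\,T_0(\Pi)\,T(\Pi')=T^{o(1)},\qquad|L(s,\Pi\times\Pi')|\ge T^{3/2-o(1)}.$$
For the first bound we take $\Pi'=1\boxplus1\boxplus1$, so that the $L$-function is $L(s,\Pi)^3$.

From now on all objects depend on the member of this sequence, unless they are called fixed. We write $U\lv V$, or $V\gv U$, if $|U|\le T^{o(1)}|V|$, uniformly in any auxiliary variables. A quantity is \emph{negligible} if it is $O(T^{-c})$ for some fixed $c>0$.

Either $\Pi_\infty$ is a principal series with $|\operatorname{Re}\mu_j|<1/2$, or $\mu=(\frac{k-1}2+iu,-2iu,\frac{1-k}2+iu)$ with $u$ real. As $T_0(\Pi)\lv1$, after passing to a subsequence there is a fixed sign $\varsigma=\pm1$ with
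\begin{equation}\label{casimirs}
\tfrac12\textstyle\sum\mu_j^2+\varsigma T^2\lv T,\qquad\mu_1\mu_2\mu_3\lv T^2.
\end{equation}

Let $\lambda'$ be the Hecke eigenvalues of the contragredient of $\Pi'$. Then
$$L(s,\Pi\times\Pi')=\zeta(3s)\sum_m\lambda(m)\overline{\lambda'(m)}|m|^{-s}$$
is entire, of conductor $T^{6+o(1)}$. Apply the approximate functional equation \cite[\S5.2]{IK} and a dyadic partition. By \eqref{RS}, only ranges with $|m|=T^{3+o(1)}$ can contribute $T^{3/2-o(1)}$. So there is a function $V$, supported in an interval $[x,4x]$ with $x^{\pm1}\lv1$ and satisfying $V,V'\lv1$, such that
$$S=\sum_m\lambda(m)\overline{\lambda'(m)}\,V(|m|/T^3)$$
satisfies $S\gv T^3$. It is therefore enough to prove the following.

\begin{proposition}\label{mainprop}
For $\Pi,\Pi',V$ as above, $S\gv T^3$ is impossible.
\end{proposition}

We assume $S\gv T^3$ throughout Section \ref{s3}. If $\Pi'$ is cuspidal, let $\phi'_W$ be the cusp forms with eigenvalues $\lambda'$.

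In the Eisenstein case we make a small change. On the range of summation, $\lambda_\nu(m)-\lambda_0(m)\lv|\nu|$. Let $\mathcal N$ be the disc of radius $\eta_0/10$ about $(\eta_0,0,-\eta_0)$. If $\eta_0\gv1$ is small enough, we may replace $\lambda'$ by the mean of $\lambda_\nu$ over $\mathcal N$ and keep $S\gv T^3$. We do so, and let $\phi'_W$ be the mean of $E_\nu(W)$. Here $W$ is specified by its compactly supported restriction to $GL_2(\R)$, which may depend polynomially on $\nu$. In both cases, by \eqref{RS} or \eqref{langlands},
\begin{equation}\label{normphi}
\|\phi'_W\|\lv\sup_\nu\|W\|.
\end{equation}

\section{Initial steps: test vectors and amplification}\label{s3}

For $e\in\{0,\varsigma\}$ put
$$\tau_e=E_{21}+E_{32}+eE_{23},\qquad\tau_e'=\tau_e^2-e=E_{31}-eE_{11}.$$
These span the centralizer of $\tau_e$ in the Lie algebra of $G$, which is a complement to the Lie algebra of $P$. Define two abelian groups $Z$ and $A$, and a character of $A$, by
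$$z(t,t')=\exp(t\tau_0+t'\tau_0'),\qquad a(r,r')=\exp(r\tau_\varsigma+r'\tau'_\varsigma),\qquad\chi(a(r,r'))=e^{2i\varsigma Tr}.$$
Both groups meet $P$ trivially, and their elements have first row $(*,0,0)$. On the open sets $PZ$ and $PA$, Haar measure is $dp\,dz$ and $dp\,da$.

\subsection{The test vector}
Use the coordinates $h=\left(\begin{smallmatrix}y_1&0\\x&y_2\end{smallmatrix}\right)$ on $N_2(\R)\backslash GL_2(\R)$. Let $\mathcal S$ be the class of functions
$$c_T\,\Theta\Big(\frac{y_1-T^2}{T^{7/4}},\ \frac x{T^{3/4}},\ \frac{y_2-T}{T^{1/2}}\Big),$$
where $\Theta$ is supported in $[-1,1]^3$ and each of its derivatives is $\lv1$. We choose $c_T$ so that one fixed non-zero $\Theta$ gives a function $W$ of norm $1$. This $W$ will be our test vector in both representations. Every member of $\mathcal S$ has norm $\lv1$ and is supported on $D=T^3(1+O(T^{-1/4}))$. We say that an operator is $\mathcal O(M)$ if it maps $\mathcal S$ into $M\mathcal S$.

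\begin{lemma}\label{local}
On $\Pi_\infty$, the operators $\tau_\varsigma-2i\varsigma T$ and $\tau'_\varsigma$ are $\mathcal O(1)$. On the representations defining $\phi'_W$, we have for every fixed matrix $Y$
$$\tau_0=\mathcal O(1),\qquad E_{31}=\mathcal O(T^{-1/4}),\qquad Y-iT\tr(\tau_0Y)=\mathcal O(T^{3/4}).$$
\end{lemma}
\begin{proof}
Matrix multiplication gives
\begin{equation}\label{paction}
\begin{gathered}
E_{11}=y_1\partial_{y_1}+x\partial_x,\quad E_{22}=y_2\partial_{y_2},\quad E_{21}=y_2\partial_x,\quad E_{13}=ix,\quad E_{23}=iy_2,\\
E_{12}=iy_1/y_2-(xy_1/y_2)\partial_{y_1}+x\partial_{y_2}.
\end{gathered}
\end{equation}
This proves the last claim for these six matrices, and so for $E_{33}$.

Let $\LL_{jk}$ be differentiation by $E_{jk}$ on the left. In our coordinates
$$\LL_{11}=y_1\partial_{y_1}=\mathcal O(T^{1/4}),\quad\LL_{22}=x\partial_x+y_2\partial_{y_2}=\mathcal O(T^{1/2}),\quad\LL_{21}=y_1\partial_x=\mathcal O(T^{5/4}),$$
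$$E_{31}=y_1^{-1}\LL_{31},\qquad E_{32}=y_2^{-1}\LL_{32}-(x/y_2)E_{31}.$$
The centre of the enveloping algebra has generators with leading terms $\frac12\sum\LL_{jk}\LL_{kj}$ and $\det(\LL_{jk})$. Order their monomials so that $\LL_{12},\LL_{23},\LL_{13}$ are applied first. On a Whittaker function these act by $i,i,0$. The first generator becomes $i\LL_{21}+i\LL_{32}$ plus a quadratic polynomial in $\LL_{11},\LL_{22}$. In the second, the terms involving $\LL_{31}$ or $\LL_{32}$ are $-\LL_{31}-i\LL_{11}\LL_{32}$ and a constant multiple of $\LL_{32}$. Hence on the Whittaker model
$$\LL_{32}=-\LL_{21}-iC_2+\mathcal Q_2,\qquad\LL_{31}=-C_2\LL_{11}+C_3+\mathcal Q_3.$$
Here $C_2=\frac12\sum\mu_j^2$, and $C_3\ll1+|C_2|+|\mu_1\mu_2\mu_3|$ is a polynomial in the infinitesimal character. The fixed polynomial $\mathcal Q_2$ is quadratic in $\LL_{11},\LL_{22}$. The fixed polynomial $\mathcal Q_3$ has degree at most $3$ in $\LL_{11},\LL_{22},\LL_{21}$, when $\LL_{21}$ is counted twice. So $\mathcal Q_2=\mathcal O(T)$ and $\mathcal Q_3=\mathcal O(T^{7/4})$.

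For $\phi'_W$ we have $C_2,C_3\lv1$, so $E_{31}=\mathcal O(T^{-1/4})$. For $\Pi_\infty$, \eqref{casimirs} gives
$$E_{31}=\varsigma(T^2/y_1)\LL_{11}+\mathcal O(1)=\varsigma E_{11}+\mathcal O(1).$$
With $e=0$ in the first case and $e=\varsigma$ in the second, we then get
$$E_{32}=-(y_1/y_2)\partial_x+ieT^2/y_2+\mathcal O(1).$$
For $e=0$ this is $\mathcal O(T^{1/4})$. In both cases
$$\tau_e=(y_2-y_1/y_2)\partial_x+ie(y_2+T^2/y_2)+\mathcal O(1)=2ieT+\mathcal O(1).\qedhere$$
\end{proof}

Put $\phi=\phi_W$ and $\phi'=\phi'_W$.

\begin{lemma}
The restriction of $\phi'$ to $P$ is $[\lambda'(m)W]$.
\end{lemma}
\begin{proof}
We must show that no degenerate terms occur in the Eisenstein case. By \eqref{paction}, the operator
$$E_{23}^2E_{12}-E_{13}^2E_{21}+E_{13}E_{23}(E_{11}-E_{22})$$
acts on Whittaker functions as multiplication by $-iy_1y_2$. So $\phi'$ is its image of $\phi'_{W''}$, where $W''=iW/(y_1y_2)$. For a character of $N_3$ that is trivial on $n_{12}$, the term $iy_1/y_2$ is missing from \eqref{paction}, and the same computation shows that the operator acts as $0$ on $P$. It also kills the constant term along the unipotent radical of $P$, because $E_{13}$ and $E_{23}$ do. These are all the degenerate terms.
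\end{proof}

\subsection{Amplification}
For $H\ge1$ let $\omega_H:X\to[0,1]$ be a smoothing of the indicator function of $\{\rho\ge1/H\}$. We take it to be $1$ for $\rho\ge2/H$ and $0$ for $\rho\le1/(2H)$, with derivatives bounded independently of $H$. Let $\beta>0$ be the absolute constant chosen in Lemma \ref{density}, and put
$$b=\diag(T^{-2\beta},T^\beta,T^\beta),\qquad\omega^*(g)=\omega_{T^{\beta/4}}(gb).$$

\begin{definition}\label{defI}
Let $\gamma_0\in\Gamma\smallsetminus\Gamma_P$ with $\|\gamma_0\|\lv1$. For $p\in P$ there is at most one $a=a(r,r')$ with $|r|,|r'|\le1$ and $\gamma_0pa\in P$. Let $\omega$ be a function on $P$, supported on points with $\|p\|\lv1$ for which $a$ exists. Assume that $\omega$ and its Lipschitz constant are $\lv1$. The \emph{correlation integral} of two functions $f_1,f_2$ on $G$ is
$$I(f_1,f_2)=\int_P\omega(p)\,\chi(a)^{-1}f_2(\gamma_0pa)\,\overline{f_1(p)}\,dp.$$
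\end{definition}

\begin{proposition}\label{amp}
There are $\gamma_0,\omega$ as above, and integral matrices $h_1,h_2\in P$ with entries $\lv1$, such that the functions $f_j(g)=\omega^*(g)\phi'(h_jg)$ satisfy $I(f_1,f_2)\gv1$.
\end{proposition}
\begin{proof}
Let $\varphi$ be a standard smooth probability density on $A$, supported on $|r|,|r'|\le\eta\le1/4$. Put
$$W_1=\int_A\varphi(a)\chi(a)^{-1}\,\Pi_\infty(a)W\,da.$$
Lemma \ref{local} gives $\|W_1-W\|\lv\eta$. We choose $\eta\gv1$ so that $\|W_1-W\|\le1/2$.

Let
$$\psi_1(p)=\overline V\big((2\pi)^{-3}|\det p|^{-1}\big)\phi'(p).$$
Then $\psi_1=[W_m]$ with $W_m=\lambda'(m)\overline V(|m|/D)W$. The Hecke operators of $GL_2(\Z)$ act on functions on $\Gamma_P\backslash P$ by
$$\mathcal T_n\psi_1(p)=\frac1n\sum_{n_1n_2=n}\ \sum_{x\bmod n_2}\psi_1\Big(\begin{pmatrix}n_1&x\\0&n_2\end{pmatrix}p\Big).$$
Summing over $x$ in the Fourier expansion, we find
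\begin{equation}\label{Tn}
\mathcal T_n\psi_1=\Big[\sum_{n_1n_2=n,\ n_1\mid m_1,\ n_2\mid m_2}W_{(m_1n_2/n_1,\,m_2/n_2)}\Big].
\end{equation}

For a prime $\ell$ we have $\lambda(\ell^3,1)=\lambda(\ell,1)^3-2|\lambda(\ell,1)|^2+1$. So there is $n_\ell\in\{\ell,\ell^3\}$ with $|\lambda(n_\ell,1)|\ge1/3$. For a parameter $L\lv1$, set
$$\psi=\sum_{L<\ell\le2L}\frac{\lambda(n_\ell,1)}{|\lambda(n_\ell,1)|}\,\mathcal T_{n_\ell}\psi_1.$$
A prime $\ell$ contributes to the $m$-th coefficient only if $\ell\mid m_1m_2$. So each coefficient has $O(\log T)$ terms, and \eqref{parseval} gives $\|\psi\|^2\lv L$. By \eqref{parseval} and \eqref{Tn},
$$\int_{\Gamma_P\backslash P}\phi_{W_1}\overline{\mathcal T_n\psi_1}\,dp=\sum_m\overline{\lambda'(m)}\,\mathcal V(m)\sum_{n_1n_2=n,\ n_2\mid m_1}\lambda\Big(\frac{m_1n_1}{n_2},m_2n_2\Big),$$
where $\mathcal V$ is supported on $|m|\lv T^3$ and
$$\mathcal V(m)=T^{-3}\big(\langle W_1,W\rangle V(|m|/T^3)+O(T^{-1/5})\big).$$
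For $n=n_\ell$, the inner sum is $\lambda(n,1)\lambda(m)$ minus the terms of \eqref{hecke} with $n_3>1$. Those terms need $\ell\mid m_2$, and their indices have size $|m|n/n_3^3\le|m|$. By Cauchy's inequality in $(\ell,m)$, their total contribution is $\lv L^{1/2}$.

The factors $T^{o(1)}$ so far do not depend on $L$. Hence there is $H_0\lv1$, tending to infinity, such that for $L=H_0^{10}$,
\begin{equation}\label{ampbounds}
\Big|\int_{\Gamma_P\backslash P}\phi_{W_1}\overline\psi\,dp\Big|\ge\frac L{H_0},\qquad\|\psi\|^2\|\varphi\|^2\le H_0L,\qquad\|\phi\|\le H_0.
\end{equation}

Define a function on $\Gamma_P\backslash G$, supported on $PA$, by
$$\tilde\psi(pa)=\omega_H(p)\,\omega^*(p)\,\psi(p)\,\varphi(a)\chi(a).$$
Without the two cutoffs, $\int\phi\,\overline{\tilde\psi}\,dg$ would equal the integral in \eqref{ampbounds}. We bound the error.

If $\psi(p)\varphi(a)\ne0$, then the last row of $g=pa\in SL_3(\R)$ is $\lv1$. The number of primitive row vectors $v$ with $|vg|\lv1$ is $\lv1+1/\rho(g)$, by Minkowski's second theorem. If also $\omega_H(p)\omega^*(p)\neq1$, then $\rho(g)\ll1/H$ or $\rho(gb)\ll T^{-\beta/4}$, since $a$ and $b^{-1}ab$ are bounded. Call this set $\mathcal E\subset X$. Cauchy's inequality, and Lemma \ref{cusp} for $W$ and $\Pi_\infty(b)W$, show that the error is
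$$\lv\Big(\int_X|\phi|^2(1+1/\rho)^2\Big)^{1/4}\Big(\int_{\mathcal E}|\phi|^2\Big)^{1/4}\lv(H^{-3}+T^{-3\beta/4})^{1/4}.$$
We choose $H\lv1$ so that it is at most $1$.

Let $\Psi(g)=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\tilde\psi(\gamma g)$. Then $|\langle\phi,\Psi\rangle|\ge L/(2H_0)$, and so
\begin{equation}\label{offdiag}
\|\Psi\|^2-\|\tilde\psi\|^2\ge L^2/(4H_0^4)-H_0L\ge1.
\end{equation}
Every point of the support of $\omega_H\psi$ is $\Gamma_P$-equivalent to one with $\|p\|\lv1$. Choose a function $\xi$ on $P$, supported on $\|p\|\lv1$ and with Lipschitz constant $\lv1$, whose $\Gamma_P$-translates sum to $1$ on that support. Put $\xi(pa)=\xi(p)$. The left side of \eqref{offdiag} equals
$$\sum_{\gamma_0\in\Gamma\smallsetminus\Gamma_P}\int_G(\xi\tilde\psi)(\gamma_0g)\,\overline{(\xi\tilde\psi)(g)}\,dg,$$
and only $\gamma_0$ with $\|\gamma_0\|\lv1$ contribute. Write $g=pa_1$ and $\gamma_0g=p'a_2$. Then $p'=\gamma_0pa$ with $a=a_1a_2^{-1}$, and the characters combine to $\chi(a)^{-1}$. Integrate over $a_1$ and expand both copies of $\psi$. We obtain a sum of $T^{o(1)}$ correlation integrals of the stated form, so one of them is $\gv1$.
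\end{proof}

\section{Outline of proof}\label{s4}

This section is informal and is not used later. When $\Pi'=1\boxplus1\boxplus1$, the norm $\|\Psi\|^2$ is an amplified sixth moment of $L$-functions on $GL(3)$. It runs over the roughly $T^3$ forms whose parameters are within $O(1)$ of those of $\Pi$. The trivial bound $I\lv1$ gives exactly the convexity bound, so any power saving in $I$ will do.

The group $P$ is a symplectic manifold, and the integral $I$ compares $\phi'$ with its image under the canonical transformation $p\mapsto\gamma_0pa$. By Lemma \ref{local}, $\phi'$ is also nearly invariant under the maps $p\mapsto\gamma pz$, with $\gamma\in\Gamma$ and $z\in Z$. Letting $z$ move a distance $K=T^\kappa$ in the direction $E_{31}$ gives about $K$ such maps at each point. If $I$ is large, then by positivity $\phi'$ correlates with its average over long words in the two kinds of maps. Because $A$ and $Z$ have a common eigenvector, the derivatives of a word are at most about $K^2$, whatever its length.

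The maps generate an infinite dimensional group. Their $d$-jets fill out at least $d^2/2$ dimensions, and on a cube of side $K^{-10}$ we can see jets of order $d\asymp1/\kappa$ at precision $1/T$. So on such a cube the words give $T^{c/\kappa}$ distinguishable maps. On a cube of side $T^{-\theta}$ there is room for only $T^{C(\theta)}$ of them. If $\kappa$ is small, then at some intermediate scale the words fall into clusters whose members differ by slightly more than $1/T$.

Such a small displacement only multiplies $\phi'$ by a phase of frequency $T^{O(\theta)}$. These phases cancel within a cluster, provided that $|\phi'|^2$ is not concentrated at that scale. We prove the required non-concentration first.

\section{Unipotent invariance and non-concentration}\label{s5}

\begin{definition}\label{regular}
Let $\Gamma'\subset\Gamma$ have index $\lv1$, and fix $0<\epsilon\le1/4$. A smooth function $f$ on $\Gamma'\backslash G$ is \emph{$\epsilon$-regular} if $\|f\|_2\lv1$ and the following holds. Let $\mathcal D$ be any fixed product, possibly empty, of the operators
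$$\tau_0,\qquad T^\epsilon E_{31},\qquad T^{\epsilon-1}\big(Y-iT\tr(\tau_0Y)\big).$$
Then the mean of $|\mathcal Df|^2$ is $\lv1$ on every ball in $G$ of radius $T^{-\epsilon}$ whose centre satisfies $\|g\|\le T^{\epsilon/10}$.
\end{definition}

\begin{proposition}\label{reg}
There is an absolute $\epsilon>0$ for which the functions $f_1,f_2$ of Proposition \ref{amp} are $\epsilon$-regular.
\end{proposition}

Let $W'\in\mathcal S$, and consider the measure $\mm=|\phi'_{W'}|^2dg$ on $X$. Its mass is $\lv1$ by \eqref{normphi}. Write $E^+$ for the $T^{-1/100}$-neighbourhood of a set $E$. The next lemma is the usual commutator argument for microlocal lifts \cite{Zel}.

\begin{lemma}\label{invariance}
Let $z$ be a random element of $Z$ with $\|z\|\le T^{1/100}$. For every Borel set $E\subset X$,
$$\mm(E)\lv\sup_{x\in X}\operatorname{Prob}(xz\in E^+)+T^{-1/10}.$$
\end{lemma}
\begin{proof}
Let $F$ be a smooth function with bounded derivatives. Put $\phi''=\phi'_{W'}$ and $\mathcal C=\sum E_{jk}E_{kj}$. In the identity $\langle\mathcal C(F\phi''),\phi''\rangle=\langle F\phi'',\mathcal C\phi''\rangle$, expand the left side by the product rule. Since $\|\mathcal C\phi''\|\lv1$, we get
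$$\sum_{j,k}\langle(E_{jk}F)(E_{kj}\phi''),\phi''\rangle\lv\|F\|_{C^2}.$$
By Lemma \ref{local}, the left side is $iT\,\mm(\tau_0F)$ up to an error $\lv T^{3/4}\|F\|_{C^1}$. So $\mm(\tau_0F)\lv T^{-1/4}\|F\|_{C^2}$. Integration by parts and Lemma \ref{local} give the same bound for $\mm(E_{31}F)$.

Choose $1_E\le F\le1_{E^+}$ with $\|F\|_{C^2}\ll T^{2/100}$. Its translates along the segment from $1$ to $z$ have $C^2$-norm $\ll T^{6/100}$. Integrating along this segment gives $\mm(F)=\mm(F(\cdot\,z))+O(T^{-1/10})$. Now average over $z$.
\end{proof}

Put $u(t)=z(t,0)$ and $q_0=E_{13}-E_{22}+E_{31}$. The identity component $SO(q_0)^\circ$ of $\{h\in G:hq_0\,{}^th=q_0\}$ is a principal $SL_2$ containing $u(t)$. The following is part of \cite[Theorem 1.2]{LMWY}, written for left quotients.

\begin{theorem}[Lindenstrauss--Mohammadi--Wang--Yang]\label{ratner}
There are an absolute constant $A_0$ and a Sobolev norm $\operatorname{Sob}$ such that for all $x\in X$, $R\ge A_0$ and $M\ge R^{A_0}$, one of the following holds.
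\begin{enumerate}
\item For all $F\in C_c^\infty(X)$, the mean of $F(xu(t))$ over $0\le t\le M$ differs from the mean of $F$ over $X$ by at most $R^{-1/A_0}\operatorname{Sob}(F)$.
\item There is a periodic orbit $\mathcal Y$ of volume at most $R^{A_0}$, either of $SO(q_0)^\circ$ or of the unipotent radical of a proper parabolic subgroup, and there is $g'$ with $\|g'\|\le R^{A_0}$, such that
$$\operatorname{dist}(xu(t),\mathcal Yg')\le R^{A_0}(t/M)^{1/A_0}\qquad(0\le t\le M).$$
\end{enumerate}
\end{theorem}

For a symmetric matrix $Q$ write $Q[g]=g^{-1}Q\,{}^tg^{-1}$.

\begin{lemma}\label{dioph}
There is an absolute $C_0\ge\max(A_0,1)$ with the following property. Suppose that $R\ge C_0$, $M\ge R^{C_0}$, $\|g\|\le R$, and that (2) holds for $x=\Gamma g$. Then there is either
\begin{enumerate}
\item[(a)] an integral column vector $v\ne0$ of size at most $R^{C_0}$, such that the first entry of $g^{-1}v$ has size at most $R^{C_0}M^{-1/C_0}$; or
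\item[(b)] a non-singular integral symmetric matrix $Q$ of size at most $R^{C_0}$, such that $Q[g]$ is within $R^{C_0}M^{-1/C_0}$ of $\R q_0+\R E_{33}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ act on the right on row vectors, column vectors and symmetric matrices, by $vg$, $g^{-1}v$ and $v[g]$. Write $v\cdot g$ in each case.

A periodic orbit of $SO(q_0)^\circ$ comes from an integral quadratic form, whose determinant is bounded by a power of the volume \cite[\S17]{EMV}. A periodic orbit of a unipotent radical fixes a primitive vector of the lattice, or of its dual, or both. Its volume is comparable to the cube of the length of this vector, or to the square of the product of the two lengths. So in one of the three representations there is a vector $\xi$ of size $R^{O(1)}$ such that every $\Gamma g''\in\mathcal Yg'$ has $v\cdot g''=\xi$ for some non-zero integral $v$. In the third representation $v$ is non-singular.

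For $0\le t\le1$ we obtain integral $v_t$ with $v_t\cdot gu(t)=\xi+O(R^{O(1)}M^{-1/A_0})$. As $\|gu(t)\|\ll R$, distinct integral vectors have images at least $R^{-O(1)}$ apart. Hence $v_t=v$ is constant, and $v\cdot g$ is within $R^{O(1)}M^{-1/A_0}$ of the subspace fixed by $u(1)$.

For symmetric matrices this subspace is $\R q_0+\R E_{33}$, which gives (b). For columns it is spanned by ${}^t(0,0,1)$, which gives (a). For rows it is spanned by $(1,0,0)$, and a short integral column vector annihilated by $v$ satisfies (a).
\end{proof}

\begin{lemma}\label{density}
Let $\beta=1/(800C_0)$, and let $\epsilon>0$ be a sufficiently small absolute constant. Let $B\subset G$ be a ball of radius $T^{-\epsilon}$ whose centre has norm at most $T^{\epsilon/9}$. Then $E=\{g\in B:\rho(gb)\ge T^{-\beta/3}\}$ satisfies $\mm(E)\lv\vol(B)$.
\end{lemma}
\begin{proof}
The ball $3B$ injects into $X$. Take $M=T^{1/200}$, so that $M^{-1/C_0}=T^{-4\beta}$. Let $R$ be a fixed power of $T$, so small that all factors $R^{O(1)}$ below are at most $T^{\beta/10}$. We choose $\epsilon$ after $R$. Call a quantity \emph{tiny} if it is $O(R^{O(1)}T^{-4\beta})$.

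On $E^+$ we have $\rho(gb)\ge T^{-\beta/2}$. Therefore
\begin{equation}\label{nov}
\begin{gathered}
\text{if $g\in E^+$, no integral column $v\neq0$ of size $R^{O(1)}$}\\
\text{makes the first entry of $g^{-1}v$ tiny.}
\end{gathered}
\end{equation}
In particular (a) never holds on $E^+$. Let $E_1$ be the set of points of $E$ within $T^{-1/100}$ of a point satisfying (b), and let $E_2=E\smallsetminus E_1$.

Every point of $E_2^+$ satisfies (1) of Theorem \ref{ratner}. Consider a segment $xu([0,M])$, and apply (1) from its first visit to $E_2^+$, with $F$ a bump function equal to $1$ on $2B$. The proportion of time spent in $E_2^+$ is $\ll\vol(B)+R^{-1/A_0}T^{O(\epsilon)}$. For small $\epsilon$, Lemma \ref{invariance} gives $\mm(E_2)\lv\vol(B)$.

For $E_1$ we use the direction $E_{31}$. Suppose that $g\in E_1^+$ and $\Gamma gz(0,t')\in E_1^+$, where $0\le t'\le R^{C'}$ for a fixed $C'$. Since $q_0[z(0,-t')]=q_0+2t'E_{33}$, there are non-singular integral $Q,Q'$ such that, up to tiny errors,
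$$Q[g]=x_1q_0+x_2E_{33},\qquad Q'[g]=x_3q_0+(x_4+2x_3t')E_{33}.$$
Here $|x_1|,|x_3|\ge1/2$, because the determinants are non-zero integers. Also $x_j\ll R^{C_0+2}$. The matrix
$$Q''=Q'-\tfrac13\tr(Q^{-1}Q')\,Q$$
is rational of height $R^{O(1)}$. As $q_0^{-1}E_{33}$ is nilpotent, up to a tiny error we have
$$Q''[g]=(x_4+2x_3t'-x_2x_3/x_1)E_{33}.$$
So the first row of $g^{-1}Q''$ is tiny, and \eqref{nov} forces $Q''=0$. It follows that $t'\ll R^{C_0+2}$.

Take $C'=C_0+3$. Then any segment $xz(0,[0,R^{C'}])$ spends a proportion $O(1/R)$ of its time in $E_1^+$. Lemma \ref{invariance} gives $\mm(E_1)\lv1/R$, which is at most $\vol(B)$ for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Both functions are invariant under the principal congruence subgroup $\Gamma'$ of level $\det(h_1h_2)$, and $\|f_j\|_2\lv1$. Take $\epsilon\le\beta$ as in Lemma \ref{density}.

We have $b^{-1}E_{k1}b=T^{-3\beta}E_{k1}$ and $b^{-1}E_{1k}b=T^{3\beta}E_{1k}$ for $k=2,3$, and $b$ commutes with the other matrix units. So products of $\tau_0$, $T^\epsilon E_{31}$ and $T^{\epsilon-1}Y$ take $\omega^*$ to bounded functions. By the product rule and Lemma \ref{local}, $|\mathcal Df_j(g)|$ is at most a sum of $O(1)$ terms $|\phi'_{W'}(h_jg)|$ with $W'\in\mathcal S$. It vanishes unless $\rho(gb)\gg T^{-\beta/4}$, and then $\rho(h_jgb)\ge T^{-\beta/3}$. Now apply Lemma \ref{density} to the left translate of the ball by $h_j$.
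\end{proof}

\section{The correlation problem}\label{s6}

\begin{theorem}\label{corr}
Let $f_1,f_2$ be $\epsilon$-regular functions on $\Gamma'\backslash G$, and let $I(f_1,f_2)$ be as in Definition \ref{defI}. Then $I(f_1,f_2)\gv1$ is impossible.
\end{theorem}

We assume that $I(f_1,f_2)\gv1$. Put $\theta=\epsilon/10$ and $K=T^\kappa$. The fixed number $0<\kappa\le\theta/100$ will be chosen in \S\ref{stop}.

Let $\Omega=\{p\in P:\|p\|\le H_1\}$. We take $H_1\lv1$ so large that $\Omega$ contains the unit neighbourhoods of the support of $\omega$ and of its image under $p\mapsto\gamma_0pa$. We use the six matrix entries as coordinates on $P$, and cubes refer to these coordinates. On $\Omega$, the Euclidean metric and measure agree with the invariant ones up to factors $T^{o(1)}$.

\subsection{Canonical transformations}
A \emph{$Z$-move} is a locally defined map $p\mapsto\gamma pz$ of $P$, where $\gamma\in\Gamma$ is constant and $z=z(t,t')$ is determined by $\gamma pz\in P$. An \emph{$A$-move} is a map $p\mapsto\gamma_0^{\pm1}pa$, with $a=a(r,r')$ determined in the same way. We call $t$ or $r$ the \emph{time} of the move.

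Let $\alpha$ be the left-invariant $1$-form on $P$ with $\alpha(Y)=\tr(\tau_0Y)=\tr(\tau_\varsigma Y)$. The $2$-form $d\alpha$ is non-degenerate, because the centralizer of $\tau_0$ is a complement to the Lie algebra of $P$. We have $\tr(\tau_e^2)=2e$ and $\tr(\tau_e\tau'_e)=0$. Hence
\begin{equation}\label{contact}
\text{a $Z$-move preserves $\alpha$, and an $A$-move pulls $\alpha$ back to $\alpha+2\varsigma\,dr$.}
\end{equation}
In particular, all moves preserve $d\alpha$ and the measure $dp$.

Suppose that a move sends $p$ to $p'=\gamma pm$, with $m$ in $Z$ or $A$. Then it sends a nearby point $px$ to $p'x'$, where
\begin{equation}\label{dress}
x'=m^{-1}xm\cdot m'',
\end{equation}
and $m''$ is the element of the same group for which $x'\in P$. Let $\mathcal B(y)$ be the set of $x\in P(\mathbb C)$ such that the entries of $x-1$ are bounded in absolute value by those of
$$y\begin{pmatrix}1&K^{-2}&K^{-2}\\1&K^{-1}&K^{-1}\\0&0&0\end{pmatrix}.$$

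\begin{lemma}\label{distortion}
Suppose that $|r|,|r'|\le1$, or that $|t|\le1$ and $|t'|\le K$. For $y$ below an absolute constant, \eqref{dress} defines a holomorphic map $\mathcal B(y)\to\mathcal B(O(y))$. The two parameters of $m''$ are holomorphic, of size $O(y/K)$ and $O(Ky)$.
\end{lemma}
\begin{proof}
Write matrices in blocks of sizes $1$ and $2$. Then $x-1$ has the shape
$$\begin{pmatrix}O(y)&O(y/K^2)\\O(y)&O(y/K)\end{pmatrix}.$$
If $m$ is bounded, conjugation by $m$ preserves this shape, since $m$ is block lower triangular. The first parameter of $m''$ depends only on the last two entries of the last row, so it is $O(y/K)$. The second is $O(y)$. Thus $m''-1$ has the same shape, and the claim follows.

It remains to treat $m=1+t'E_{31}$. With $Y=x-1$ we have
$$m^{-1}Ym=Y+t'YE_{31}-t'E_{31}Y-t'^2E_{31}YE_{31}.$$
This has the same shape, except that the $(3,1)$ entry is $O(Ky)$. So $m''=z(O(y/K),O(Ky))$. Its large entry adds $O(Ky)$ times the third column to the first, which changes the first two rows by $O(y^2)$. Hence $x'\in\mathcal B(O(y))$.
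\end{proof}

If $x$ has first row $(*,0,0)$, then so does $x'$. The lower right block of $x'$ then depends only on the time of the move and on the lower right block $\bar x=\left(\begin{smallmatrix}y&\xi\\0&1\end{smallmatrix}\right)$ of $x$. Let $\bar\tau=\left(\begin{smallmatrix}0&e\\1&0\end{smallmatrix}\right)$, with $e=0$ for a $Z$-move and $e=\varsigma$ for an $A$-move. Differentiating \eqref{dress} in the time, we find that $\bar x$ moves with velocity $-\bar\tau\bar x+y\,\bar x\bar\tau+\xi\bar x$. That is,
$$\dot y=2y\xi,\qquad\dot\xi=\xi^2+e(y^2-1).$$
In the coordinates $u=y^{-1/2}$, $v=\xi y^{-1/2}$, this is the flow of the vector field
$$V_e=-v\partial_u+e(u^{-3}-u)\partial_v,$$
which vanishes at the base point $(u,v)=(1,0)$.

\begin{lemma}\label{jets}
Fix $d\ge1$, and let $J$ be large in terms of $d$. For $\mathbf t=(t_1,r_1,\dots,t_J,r_J)\in[-3,3]^{2J}$, follow the flows of $V_0$ and $V_\varsigma$ alternately for these times. Let $\Xi(\mathbf t)$ be the $d$-jet at $(1,0)$ of the resulting map. Then there is $c>0$ such that the preimage under $\Xi$ of any union of $M$ balls of radius $\sigma\le1$ has measure $O((M\sigma^{d^2/2})^c)$.
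\end{lemma}
\begin{proof}
The two fields generate a Lie algebra containing $v\partial_u$ and $g_1\partial_v$, where
$$g_1=u^{-3}-u=-4(u-1)+6(u-1)^2+\cdots.$$
For functions $g,h$ of $u$ we have $[g\partial_v,[h\partial_v,v\partial_u]]=-(gh)'\partial_v$. So the algebra contains $g_k\partial_v$ for all $k$, where
$$g_2=(g_1^2)'+8g_1=-96(u-1)^2+\cdots,\qquad g_{k+1}=(g_2g_k)'\quad(k\ge2).$$
The function $g_k$ vanishes to order exactly $k$ at $u=1$. Bracketing $j$ times with $v\partial_u$ gives a field with $\partial_v$-component $v^jg_k^{(j)}$. For $0\le j\le k$, its lowest term is a non-zero multiple of $v^j(u-1)^{k-j}$. So the $d$-jets of the algebra span a space of dimension $n\ge d^2/2$.

The two flows therefore generate a Lie group of $d$-jets of dimension $n$. By Chow's theorem, $\Xi$ has rank $n$ at some point once $J$ is large. So some $n\times n$ minor of its derivative is a non-zero analytic function.

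The set where this minor is at most $y$ in absolute value has measure $O(y^{c'})$ for some $c'>0$. Cover the rest by $y^{-O(1)}$ balls on which the inverse function theorem applies to the minor. This bounds the measure of the preimage by $O(y^{c'}+y^{-O(1)}M\sigma^n)$. Now optimize $y$.
\end{proof}

\subsection{Averaging over returns}
Let $\mathcal D$ be as in Definition \ref{regular}, and let $z=z(t,t')$ with $|t|\le1$ and $|t'|\le K$. We claim that the mean of $|\mathcal Df_j(pz)|^2$ over any cube $B$ of side $T^{-\epsilon/2}$ meeting $\Omega$ is $\lv1$.

Indeed, Sobolev's inequality on $Z$ bounds the integral over $B$ by integrals of the same type over $BzZ_1$, where $Z_1$ is the unit square in $Z$. Conjugation by $z$ expands distances by $O(K^2)$. So the $T^{-\epsilon}$-neighbourhood of $BzZ_1$ has volume $\lv\vol(B)$, and the claim follows from regularity.

Define a bounded operator $\mathcal P:L^2(\Gamma'\backslash G)\to L^2(\Omega)$ by
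$$\mathcal Pf(p)=\frac1{\eta_1K}\int_0^{\eta_1}\!\!\int_0^Kf(pz(t,t'))\,dt'\,dt,$$
and put $F_j=\mathcal Pf_j$. By the claim, $\|f_j-F_j\|_{L^2(\Omega)}\lv\eta_1+KT^{-\epsilon}$ uniformly in $\eta_1\le1$. So we can choose $\eta_1\gv1$ with $I(F_1,F_2)\gv1$. Since $Z$ centralizes $\tau_0$, the claim also shows that
\begin{equation}\label{flat}
|F_j|^2+T^{\epsilon-2}|dF_j-iTF_j\alpha|^2\ \text{ has mean }\lv1\text{ on all cubes of side }T^{-\epsilon/2}\text{ in }\Omega.
\end{equation}
Unfolding shows that $\mathcal R=\mathcal P\mathcal P^*$ is, up to a constant factor, the following average of $Z$-moves:
\begin{equation}\label{R}
\mathcal RF(p)=\frac1{\eta_1K}\sum_{\gamma\in\Gamma'}\Big(1-\frac{|t|}{\eta_1}\Big)_+\Big(1-\frac{|t'|}K\Big)_+F(\gamma pz(t,t')).
\end{equation}

\begin{lemma}\label{typical}
There are an absolute constant $0<c_1<1/2$ and a number $H_2\lv1$ with the following property. Put $\sigma=K^{-c_1}$. Call $p\in\Omega$ \emph{typical} if, for every cube $B$ of side $\sigma$ meeting $\Omega$ and every interval $\mathcal I\subset[-3,3]$ of length $\sigma$,
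$$\#\{\gamma\in\Gamma:\gamma pz(t,t')\in B\text{ for some }t\in\mathcal I,\ |t'|\le2K\}\le H_2K\sigma^7.$$
Then the $K^{-3}$-neighbourhood of the set of atypical points has negligible measure.
\end{lemma}
\begin{proof}
It suffices to consider $\lv\sigma^{-7}$ pairs $(B,\mathcal I)$. Take a bump function on $G$ equal to $1$ on
$$3B\cdot\{z(t,t'):-t\in5\mathcal I,\ |t'|\le1\},$$
where the dilations are about the centres. Let $\Theta$ be the sum of its $\Gamma$-translates. We can arrange that $\Theta$ has mean $\bar\Theta\lv\sigma^7$ and Sobolev norms $\lv\sigma^{-O(1)}$.

Let $g=p''z(t_1,t_1')$, with $p''$ within $K^{-3}$ of $p$ and $|t_1|,|t'_1|\le\sigma$. Then the count at $p$ is at most $\int_{-3K}^{3K}\Theta(gz(0,t'))\,dt'$. Matrix coefficients of smooth functions of mean zero on $X$ decay polynomially \cite[\S2.4]{KM}. So, as a function of $g\in X$, this integral has variance $\lv K^{2-c}\sigma^{-O(1)}$ for an absolute $c>0$. By Chebyshev's inequality, it exceeds $6K\bar\Theta+K\sigma^7$ only on a set of measure $\lv K^{-c}\sigma^{-O(1)}$.

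The map $(p'',t_1,t_1')\mapsto\Gamma g$ has multiplicity $\lv1$. So the neighbourhood in question also has measure $\lv K^{-c}\sigma^{-O(1)}$. This is negligible for small $c_1$.
\end{proof}

By \eqref{flat} and Lemma \ref{typical}, cutting the atypical points out of both variables changes $I(F_1,F_2)$ by a negligible amount. So we may assume that every point within $K^{-4}$ of the support of $\omega$, or of its image, is typical. The Lipschitz constant of $\omega$ is now $\lv K^3$.

Let $\mathcal UF(p)=\omega(p)\chi(a)^{-1}F(\gamma_0pa)$. Its adjoint has the same form, with $\gamma_0^{-1}$ in place of $\gamma_0$. The operator $\mathcal M=\mathcal P^*\mathcal U\mathcal P$ satisfies $\langle\mathcal Mf_2,f_1\rangle\gv1$. By the spectral theorem and H\"older's inequality, $\langle(\mathcal M^*\mathcal M)^jf_2,f_2\rangle\gv1$ for every fixed $j$. With $F=F_2$ and $J=2j-1$, this says that
\begin{equation}\label{large}
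\langle\,\mathcal U^*\mathcal R\,\mathcal U\mathcal R\cdots\mathcal U^*\mathcal R\,\mathcal UF,F\rangle\gv1,
\end{equation}
with $J$ factors $\mathcal R$. We shall show that the left side is negligible for suitable $\kappa$ and $J$.

\subsection{The words}
By \eqref{R}, the left side of \eqref{large} equals
\begin{equation}\label{words}
\int_\Omega\overline{F(p)}\sum_wc_w(p)\,e^{-iT\Phi_w(p)}F(U_wp)\,dp.
\end{equation}
Here $w=(\gamma_1,\dots,\gamma_J)$, and $c_w\lv K^{-J}$ is the product of the weights. The map $U_w$ is a composition of $A$-moves and $Z$-moves, alternately, with times $r_0,t_1,r_1,\dots,t_J,r_J$. The phase is $\Phi_w=2\varsigma\sum r_i$. By \eqref{contact},
\begin{equation}\label{action}
U_w^*\alpha=\alpha+d\Phi_w.
\end{equation}

Divide $\Omega$ into cubes of side $K^{-10}$. Fix one of them, $B_0$, with centre $p_0$. Let $\mathcal W$ be the set of words for which $c_w$ does not vanish identically on $B_0$.

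Apply Lemma \ref{distortion} to each move of a word $w\in\mathcal W$. It shows that $U_w$ and $\Phi_w$ are holomorphic and $\lv1$ on the complex ball of radius $K^{-3}$ about $p_0$. It also shows that $U_w$, its inverse and all the intermediate points have Lipschitz constant $\lv K^2$. We record three consequences.

First, put $N=\lceil1/\kappa\rceil$. On $B_0$, any function that is holomorphic and $\lv1$ on this ball is within $T^{-5}$, in $C^1$, of its Taylor polynomial of degree $N$.

Second, $U_w$ preserves $dp$. So \eqref{flat} shows that for every cube $B\subset B_0$ of side at least $T^{-\theta}$,
\begin{equation}\label{flatU}
\int_B|F(U_wp)|^2\,dp\lv\vol(B).
\end{equation}

Third, $c_w$ varies on $B_0$ by $\lv K^{-J-5}$, and at $p_0$ every $Z$-move of $w$ starts from a typical point and has $|t'|\le2K$.

Let $p'$ be the endpoint of the $i$-th $Z$-move at $p_0$, and let $v$ be the last row of $\gamma_0^{\pm1}p'$. The next time $r_i$ satisfies $v_2=-v_3\tanh r_i$ or $v_2=-v_3\tan r_i$, according to the sign $\varsigma$. Since $\gamma_0\notin\Gamma_P$, the entry $v_2$ is a non-zero integral linear form in $p'_{12},p'_{22}$, and $v_3$ does not involve these variables. So an interval of length $\sigma$ for $r_i$ confines $p'$ to $\lv\sigma^{-5}$ cubes of side $\sigma$. Applying Lemma \ref{typical} to $\gamma_1,\dots,\gamma_J$ in turn, we get
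\begin{equation}\label{count}
\#\{w\in\mathcal W:(t_1,r_1,\dots,t_J,r_J)(p_0)\text{ lies in a given cube of side }\sigma\}\lv K^J\sigma^{2J}.
\end{equation}

In particular $|\mathcal W|\lv K^J$, and by \eqref{flatU} we may replace each $c_w$ by a constant on $B_0$. It now suffices to prove that for some fixed $c>0$ and all constants $|c_w|\le1$,
\begin{equation}\label{goal}
\int_{B_0}|F(p)|\,\Big|\sum_{w\in\mathcal W}c_we^{-iT\Phi_w(p)}F(U_wp)\Big|\,dp\ll T^{-c}K^J\vol(B_0).
\end{equation}

For a cube $B\subset B_0$, put $d_B(w,w')=\sup_B|U_w-U_{w'}|$.

\begin{lemma}\label{spread}
Fix $C_1>0$. Let $\kappa$ be small in terms of $C_1$, and $J$ large in terms of $\kappa$. Suppose that $\mathcal W'\subset\mathcal W$ is a union of $T^{C_1}$ sets of $d_{B_0}$-diameter at most $T^{-3/4}$. Then $|\mathcal W'|/K^J$ is negligible.
\end{lemma}
\begin{proof}
Let $d=\lfloor1/(20\kappa)\rfloor$, and suppose that $d_{B_0}(w,w')\le T^{-3/4}$. All norms on polynomials of degree $N$ on the unit cube are equivalent. So the Taylor coefficients of $U_w-U_{w'}$ at $p_0$ of order at most $d$ are $\ll K^{10d}T^{-3/4}\le T^{-1/4}$. Hence the maps
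$$x\mapsto U_w(p_0)^{-1}U_w(p_0x)$$
for $w$ and $w'$ have $d$-jets at $x=1$ that differ by $\lv T^{-1/4}$.

Restrict to block diagonal $x$, and take lower right blocks. The map becomes the composition of the flows of $V_\varsigma$ and $V_0$ for the times $r_0,t_1,\dots,r_J$ at $p_0$. The first time $r_0$ is the same for all words. So the values of $\Xi$ on the time vectors of $\mathcal W'$ lie in $T^{C_1}$ balls of radius $O(\sigma)$. The same holds on the cubes of side $\sigma$ containing these vectors. By \eqref{count} and Lemma \ref{jets},
$$|\mathcal W'|\lv K^J\big(T^{C_1-c_1\kappa d^2/2}\big)^c.$$
The lemma follows because $\kappa d^2\to\infty$ as $\kappa\to0$.
\end{proof}

\subsection{Choosing the scale}\label{stop}
Subdivide $B_0$ repeatedly, $N$ times in all, each time dividing the side by $q=\lfloor(K^{-10}T^{\theta/2})^{1/N}\rfloor$. The cubes of the last generation have side $\asymp T^{-\theta/2}$. For a cube $B$ of any generation and $i=1,2$, let
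$$n_i(w,B)=\#\{w'\in\mathcal W:d_B(w,w')\le T^{i\theta-1}\}.$$
If $B'$ is a child of $B$, polynomial approximation gives $d_B\ll q^N(d_{B'}+T^{-5})$. Since $q^N\le T^{\theta/2}$,
\begin{equation}\label{child}
n_1(w,B')\le n_2(w,B).
\end{equation}

Let $B$ be a cube of generation less than $N$. We say that $w$ \emph{stops at $B$} if
\begin{equation}\label{stopping}
n_1(w,B)\le T^{-1/N}n_2(w,B),
\end{equation}
and this inequality fails for every ancestor of $B$. For each $w$, the cube $B_0$ is partitioned into the cubes at which $w$ stops and some cubes of the last generation.

Let $B$ be of the last generation, and consider the words that stop at no ancestor of $B$. By \eqref{child}, they satisfy
$$n_1(w,B_0)\ge T^{-1}n_1(w,B).$$
On $B$, each $U_w$ is within $T^{-1}$ of a polynomial of degree $O(1/\theta)$. So $\mathcal W$ splits into $T^{C}$ classes of $d_B$-diameter at most $T^{\theta-1}$, where $C$ depends on $\theta$ but not on $\kappa$ or $J$.

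The classes with fewer than $K^JT^{-C-1}$ words contain at most $K^J/T$ words in all. Every other word under consideration has $n_1(w,B_0)\ge K^JT^{-C-2}$. A subset of these that is $3T^{\theta-1}$-separated for $d_{B_0}$ therefore has at most $T^{C+3}$ members.

We now fix $\kappa$ and an odd $J$ so that Lemma \ref{spread} applies with $C_1=C+3$. Then the number of words that stop at no ancestor of $B$ is a negligible multiple of $K^J$. By \eqref{flat} and \eqref{flatU}, their contribution to \eqref{goal} is acceptable.

\subsection{Cancellation in a cluster}
Fix a cube $B$, and consider the words that stop at $B$. Choose a maximal subset whose $d_B$-distances exceed $T^{2\theta-1}$. Partition the stopping words into clusters $\mathcal C$, each within distance $T^{2\theta-1}$ of one member $w_0$ of this subset.

Let $n(\mathcal C)$ be the number of words of $\mathcal W$ within $2T^{2\theta-1}$ of $w_0$. The maps $U_w$ lie within $T^{-5}$ of a normed space of bounded dimension, so
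$$\sum_{\mathcal C}n(\mathcal C)\ll|\mathcal W|\lv K^J.$$
There are only $N$ generations. So \eqref{goal} will follow if each cluster contributes $O(T^{-c}n(\mathcal C)\vol(B))$ to the integral over $B$.

For $w\in\mathcal C$ put $\Delta_w=U_w-U_{w_0}$. On $B$ we have $|\Delta_w|\le T^{2\theta-1}$, and by polynomial approximation the derivative of $\Delta_w$ is $O(T^{3\theta-1})$. Integrating $dF-iTF\alpha$ along the segment from $U_{w_0}p$ to $U_wp$ gives
$$F(U_wp)=e^{iT\alpha(\Delta_w(p))}F(U_{w_0}p)+\text{error},$$
where $\alpha$ is evaluated at the point $U_{w_0}p$.

For $0\le y\le1$, the map $U_{w_0}+y\Delta_w$ is $K^3$-bi-Lipschitz with Jacobian $T^{o(1)}$. So \eqref{flat} applies to it as in \eqref{flatU}, and the root mean square of the error on $B$ is $\lv T^{2\theta-1}T^{1-\epsilon/2}=T^{-3\theta}$. This is acceptable. By Cauchy's inequality and \eqref{flatU}, it remains to show that
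\begin{equation}\label{last}
\int_B|F|^2|\Sigma|^2\,dp\ll T^{-c}n(\mathcal C)^2\vol(B),
\end{equation}
where
$$\Sigma=\sum_{w\in\mathcal C}c_we^{iTX_w},\qquad X_w=\alpha(\Delta_w)-\Phi_w+\Phi_{w_0}.$$

Expand \eqref{action} to first order in $\Delta_w$. The terms containing the derivative of $\Delta_w$ cancel in $dX_w$, and we obtain
\begin{equation}\label{ham}
dX_w=-d\alpha(\Delta_w,dU_{w_0})+O(T^{-3/2}).
\end{equation}
Thus the gradient of $TX_w$ is at most $K^3T^{2\theta}$. On a cube of side $T^{-\epsilon/2}=T^{-5\theta}$, the sum $\Sigma$ is therefore constant up to $O(T^{-2\theta}n(\mathcal C))$. By \eqref{flat}, it is enough to prove \eqref{last} with $|F|^2dp$ replaced by Lebesgue measure.

Open the square. By \eqref{stopping}, at most $T^{-1/N}n(\mathcal C)^2$ pairs $w,w'\in\mathcal C$ have $d_B(w,w')\le T^{\theta-1}$. For any other pair, \eqref{ham} and the non-degeneracy of $d\alpha$ show that the gradient of $T(X_w-X_{w'})$ is at least $K^{-3}T^\theta$ at some point of $B$.

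Rescale $B$ to the unit cube. The phase $T(X_w-X_{w'})$ is then within $O(T^{-4})$ of a real polynomial of degree at most $N$, which has a non-constant coefficient $\gg K^{-3}T^{\theta/2}\ge T^{\theta/4}$. By van der Corput's lemma \cite[Ch.~VIII, \S2]{St}, the mean of $e^{iT(X_w-X_{w'})}$ over $B$ is negligible.

This proves \eqref{last}, and hence \eqref{goal}. So \eqref{words} is negligible, which contradicts \eqref{large}. Theorem \ref{corr} is proved. \qed

\section{Proof of Theorem \ref{main} and Theorem \ref{general}}\label{s7}

\subsection{Proof of Theorem \ref{general}}
Suppose that $S\gv T^3$. Proposition \ref{amp} gives functions $f_1,f_2$ with $I(f_1,f_2)\gv1$. They are $\epsilon$-regular by Proposition \ref{reg}, and this contradicts Theorem \ref{corr}. So Proposition \ref{mainprop} holds. By \S\ref{afe}, there is no sequence of counterexamples to either bound, and Theorem \ref{general} follows. \qed

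\subsection{Proof of Theorem \ref{main}}
A cusp form of level one is not dihedral. So, by Gelbart and Jacquet \cite{GJ}, $L(s,\sym^2f)=L(s,\Pi)$ for a cuspidal representation $\Pi$ of $PGL(3)$ of level one. Its infinitesimal character is $(2iT,0,-2iT)$ if $f$ is a Maass form, and $(T-1,0,1-T)$ if $f$ is holomorphic. In both cases $T_0(\Pi)=2$ and $T(\Pi)\asymp T$. Now apply the first bound of Theorem \ref{general}. \qed

\end{document}
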